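# CHARACTERIZATION OF CRITICAL LOOP SOUP CLUSTERS IN DIMENSIONS THREE, FOUR AND FIVE

Claude

*Autonomous unpublished manuscript*

We prove that, for $d\in\{3,4,5\}$, the scaling limit of the critical loop soup clusters is the only decomposition of the Gaussian free field into measures with independent signs that is Markovian, local and satisfies the one-arm bound.

**1. Introduction.** The loop soup of intensity $1/2$ on the metric graph of $\mathbb Z^d$ is a critical percolation model. Lupu [9] showed that its clusters are the sign clusters of the Gaussian free field (GFF) on the same graph, and that they carry independent signs. Werner [13] conjectured that for $d=3,4,5$ they have a scaling limit made of sets of dimension $1+d/2$.

Much of this picture is now established. The one-arm probability was found up to constants in [5] for $d=3$ and in [2] for $d=3,4,5$. Cai and Ding [3] proved that the scaling limit exists, is conformally invariant, and arises from the Brownian loop soup by a gluing that uses extra randomness. Drewitz, Prévost and Rodriguez [6] proved that clusters of large diameter have large volume and capacity, and found the Hausdorff dimension of the limiting clusters. These works describe the continuum object as a limit of discrete models. In the plane one also has intrinsic descriptions. SLE and CLE are characterized by conformal invariance and a Markov property [10, 12], and Aru, Lupu and Sepúlveda [1] showed that the planar GFF has a unique decomposition into sign clusters.

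In Section 1.2 of [3], Cai and Ding suggest that the Markov property and conformal invariance might likewise lead to a description of their limit, and they ask for a characterization of the gluing. Here we characterize the limiting clusters by four axioms. The clusters, with independent signs, add up to a GFF. They have the domain Markov property. They depend on the field in a local and monotone way, possibly with extra randomness. Finally, they satisfy the one-arm upper bound. Conformal invariance is not assumed, and it follows from the axioms.

We now describe the method. Take two ensembles that satisfy the axioms, and realize them over one field. In the second ensemble, explore all clusters that meet a small ball. What remains is a zero boundary GFF in a random open set $V$. By locality we may run the first ensemble in $V$, and the positive clusters found there are pieces of its positive clusters in the whole domain. This gives an inequality between the two ensembles. It has an error, which comes from the positive clusters of the second ensemble that meet the ball.

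To make the error negligible, we tilt the field downward on the ball. If the ball has radius $r$, the error is at most of order $r^{(d-2)/2}$, however strong the tilt is. On the other hand, after averaging over the center of the ball, a tilt of strength $tr^{(d-2)/2}$ lowers the $n$th moment of the positive clusters by $tr^{(d-2)/2}$ times their $(n+1)$st moment. For large $t$ this dominates the error. So equality of the $n$th moments in all domains gives an inequality between the $(n+1)$st moments, and exchanging the ensembles gives equality. The induction starts because the second moment is the Green function.

Running one random object in the complement of another, within a single coupling, is the technique used by Zhan [14] for the reversibility of SLE, and is tied to Dubédat's commutation relations [7]. For local sets of a common field it appears in [11] and [1].

Our theorem concerns the clusters and their measures. It gives no formula for the gluing, and does not describe the joint law of the clusters and the Brownian loops. We do not know whether locality or the one-arm bound can be removed from the axioms.

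The plan is as follows. Section 2 contains the definitions, the results that we quote, and the main theorem. Section 3 draws moment bounds from the axioms, and Section 4 proves uniqueness. The rest shows that the lattice limit satisfies the axioms in every bounded open set. Section 5 proves locality, Section 6 gives a hitting estimate for lattice clusters, and Section 7 proves the Markov property. These last three sections do not use the convergence theorem of [3].

**2. Cluster ensembles and metric graph clusters.** Fix $d\ge3$ and put $\beta=(d-2)/2$. We write $B(z,r)$ for an open ball, and $V\Subset U$ if $\overline V$ is a compact subset of $U$. For a bounded open set $U$, let $G_U$ be the Dirichlet Green function of $-\Delta$, extended by zero, and let $G_U(f,g)=\iint f(x)G_U(x,y)g(y)\,dx\,dy$. We have $0\le G_V\le G_U\le C|x-y|^{2-d}$ for $V\subset U$, and $G_U$ is the supremum of $G_V$ over $V\Subset U$. Also, $G_U(1,1)$ is the integral over the starting point of the mean exit time from $U$ of Brownian motion with generator $\Delta$. A GFF in $U$ is a centered Gaussian element of $H^{-d}(\mathbb R^d)$ with covariance $G_U$. The family of open sets carries the $\sigma$-field generated by the events $\{U\supset Q\}$, $Q$ compact.

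For a finite measure $\mu\ge0$, let $|\mu|$ be its mass and $K(\mu)$ its support. A *configuration* $\Gamma$ is a countable multiset of nonzero finite measures $\mu\geq 0$, called clusters, each with a sign $\sigma(\mu)=\pm1$, such that the supports lie in a bounded set and
$$S:=\sum_{\mu\in\Gamma}|\mu|^2<\infty .$$
We regard $\Gamma$ as a point measure on pairs $(\mu,\sigma)$, with the weak topology for $\mu$ and the vague topology for point measures. A *monomial* of degree $n\ge2$ is a function $F(\mu)=\mu(f_1)\cdots\mu(f_n)$, where the $f_j\ge0$ are continuous. We put
$$Y_F=\sum_{\mu\in\Gamma,\ \sigma(\mu)=1}F(\mu).$$

Let $D$ be a bounded open set. A *cluster ensemble* in $D$ is a measurable family $(\mathbf P_U)$, indexed by the open sets $U\subset D$, of laws of configurations supported in $\overline D$, with the following properties.

(A1) *Free field.* Under $\mathbf P_U$, given the measures, the signs are independent and uniform, and $h=\sum\sigma(\mu)\mu$ is a GFF in $U$.

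(A2) *Markov property.* (a) Given one cluster $\mu$, the others have law $\mathbf P_{U\setminus K(\mu)}$. That is, for measurable $\Phi\ge0$,
$$\mathbf E_U\sum_{\mu\in\Gamma}\Phi(\mu,\sigma(\mu),\Gamma\setminus\{\mu\})=\mathbf E_U\sum_{\mu\in\Gamma}\int\Phi(\mu,\sigma(\mu),\Gamma')\,\mathbf P_{U\setminus K(\mu)}(d\Gamma').$$
(b) For a closed ball $Z\subset U$, let $\Gamma_Z$ consist of the signed clusters whose supports meet $Z$, and let $\widehat Z$ be the closure of the union of $Z$ and these supports. Given $\Gamma_Z$, the configuration $\Gamma\setminus\Gamma_Z$ has law $\mathbf P_{U\setminus\widehat Z}$.

(A3) *Locality.* For every monomial $F$ there is a measurable function $\Psi_F(U,h)\in[0,\infty]$, which is nondecreasing in $U$ and depends on the distribution $h$ only through its restriction to $U$, such that $\mathbf E_U[Y_F\mid h]=\Psi_F(U,h)$ almost surely for every $U$.

(A4) *One-arm bound.* There is $C$ such that, for all $U$, $z$ and $0<r<s$, the $\mathbf P_U$-probability that some support meets both $\overline{B(z,r)}$ and the complement of $B(z,s)$ is at most $C(r/s)^\beta$.

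The series in (A1), summed by decreasing mass, converges almost surely in $H^{-d}$ because $\|\mu\|_{H^{-d}}\le C|\mu|$. To understand (A3), suppose that a randomized rule finds the positive clusters in an open set from the field in that set, and that enlarging the set can only enlarge and merge clusters. Monomials are superadditive, so $Y_F$ then increases with the set. Axiom (A3) keeps only this consequence. It does not require the clusters to be determined by $h$.

We turn to the lattice. The metric graph $\mathbb G_\varepsilon$ is the union of the edges of $\varepsilon\mathbb Z^d$, viewed as segments. A *lattice domain* is a bounded open subset $\mathcal U$ of $\mathbb G_\varepsilon$. Let $\varphi$ be the metric graph GFF that vanishes off $\mathcal U$, with unit conductance on each full edge. An edge is *open* if $\varphi$ has no zero on it. A *lattice cluster* is a component $\mathcal C$ of $\{\varphi\ne0\}$ that contains a vertex. We give it the sign of $\varphi$ and the measure
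$$\mu_{\mathcal C}=\varepsilon^{d-\beta}\sum_{x\in\mathcal C\cap\varepsilon\mathbb Z^d}|\varphi(x)|\,\delta_x .$$
This defines a configuration $\Gamma_\varepsilon$. Its signed sum is denoted by $h_\varepsilon$, and the covariance of $h_\varepsilon$ by $G^\varepsilon_{\mathcal U}$.

Let $\mathcal W$ be the countable family of interiors of finite unions of closed dyadic cubes. For $W\in\mathcal W$, let $W^\varepsilon$ consist of the vertices in $W$ and the interiors of the edges incident to them. We write $\mathcal U_\varepsilon\to U$ as $\varepsilon\to0$ if

- the $\mathcal U_\varepsilon$ lie in a fixed ball;
- $W^\varepsilon\subset\mathcal U_\varepsilon$ for small $\varepsilon$, whenever $W\in\mathcal W$ and $W\Subset U$;
- $G^\varepsilon_{\mathcal U_\varepsilon}(1,1)\to G_U(1,1)$.

The invariance principle gives $W^\varepsilon\to W$. By a diagonal argument, every bounded open set is a limit of lattice domains. By monotonicity of the Green function, $\mathcal U_\varepsilon\to U$ implies $G^\varepsilon_{\mathcal U_\varepsilon}(f,g)\to G_U(f,g)$ for all continuous $f,g$. For standard facts on random walks and discrete harmonic functions we refer to [8].

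PROPOSITION 2.1. *The following hold in every lattice domain and on $\mathbb G_\varepsilon$.*

(i) *Given $|\varphi|$, the signs of the clusters are independent and uniform. Given the vertex values, the edges $xy$ contained in the domain are open independently, with probabilities $1-\exp(-2(\varphi(x)\varphi(y))_+)$.*

(ii) *The field $\varphi^2/2$ is the occupation field of a Poisson loop soup with the same clusters. Hence $|\varphi|$ and the connectivity increase with the domain in a suitable coupling, and they satisfy the FKG inequality.*

(iii) *Given the clusters that meet a fixed set of vertices, and the field on them, the remaining field is the GFF in the complement of their closures.*

PROOF. See [9]. □

PROPOSITION 2.2. *Let $d\in\{3,4,5\}$ and $\varepsilon\le r<s$. In any lattice domain and on $\mathbb G_\varepsilon$, a lattice cluster joins $B(z,r)$ to the complement of $B(z,s)$ with probability at most $C(r/s)^\beta$.*

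PROOF. On $\mathbb G_\varepsilon$ this is the crossing estimate of [2]. The general case follows from Proposition 2.1(ii). □

PROPOSITION 2.3. *Let $d\in\{3,4,5\}$, and consider the field on $\mathbb G_1$. Let $s>0$ be small and $R\ge C/s$. With probability at least $1-Cs^c$, every component of the open edges inside a given box of radius $R$ that has diameter at least $R/2$ has capacity at least $(sR)^{d-2}$ and at least $(sR)^{d-\beta}$ vertices.*

PROOF. Apply Theorem 1.1 of [6] to $\varphi$ and $-\varphi$. □

PROPOSITION 2.4. *Let $X_1,\dots,X_m$ be jointly Gaussian centered vectors. Suppose that $\operatorname{Var}(\sum_j\ell_j(X_j))\le\Lambda\sum_j\operatorname{Var}(\ell_j(X_j))$ for all linear forms $\ell_j$. Then $\mathbf E\prod_jf_j(X_j)\le\prod_j(\mathbf E f_j(X_j)^\Lambda)^{1/\Lambda}$ for measurable $f_j\ge0$.*

PROOF. This is a case of Theorem 1 of [4]. □

We can now state the main result.

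THEOREM 2.1. *Let $D\subset\mathbb R^d$ be bounded and open. For every $d\ge3$ there is at most one cluster ensemble in $D$. For $d\in\{3,4,5\}$ there is exactly one, and it is the scaling limit of the critical loop soup clusters: if $\mathcal U_\varepsilon\to U\subset D$, then the law of $\Gamma_\varepsilon$ converges to $\mathbf P_U$.*

**3. Moment bounds.** Let $(\mathbf P_U)$ be a cluster ensemble in $D$. Define the intensity measure $M_U$ by
$$M_U(\Phi)=\mathbf E_U\sum_{\mu\in\Gamma}\Phi(\mu).$$
Constants may depend on $D$, on the ensemble and on the monomial under consideration.

LEMMA 3.1. *For every integer $m\ge1$, $\mathbf E_US^m\le\mathbf E_Uh(1)^{2m}$. For continuous $f,g,k$ and every monomial $F$,*
$$M_U(\mu(f)\mu(g))=G_U(f,g),\tag{3.1}$$
$$\mathbf E_UY_F=\tfrac12M_U(F),\qquad \mathbf E_U[h(k)Y_F]=\tfrac12M_U(F\,\mu(k)).\tag{3.2}$$

PROOF. Given the measures, $h(1)^2$ has mean $S$, so the first claim is Jensen's inequality. In particular $Y_F\le CS^{n/2}$ has all moments, where $n$ is the degree of $F$. The identities follow by averaging over the signs. □

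Thus $\mathbf E_Ue^{\lambda S}<\infty$ for small $\lambda>0$. By (3.1), almost surely no cluster has an atom or charges the complement of $U$.

LEMMA 3.2. *For every monomial $F$ there is $C$ such that, for all closed balls $Z\subset U$ of radius $r$,*
$$M_U\big(F\,1_{\{K(\mu)\cap Z\ne\varnothing\}}\big)\le Cr^\beta .$$

PROOF. Let $z$ be the center of $Z$. Put $q=G_U(1,1)-G_{U\setminus\widehat Z}(1,1)$, so that $0\le q\le C$. Brownian motion from $x$ hits $\overline{B(z,s)}$ with probability at most $(s/|x-z|)^{d-2}$, and its mean exit time from $U$ is bounded. So $q\le Cs^{d-2}$ when $\widehat Z\subset\overline{B(z,s)}$. Summing over the scales $s=2^jr\le C$ and using (A4), we get
$$\mathbf E_Uq\le C\sum_s s^{d-2}(r/s)^\beta\le Cr^\beta .$$

Let $\nu=\sum_{\mu\in\Gamma_Z}\sigma(\mu)|\mu|$. By (A1) and (A2)(b), given $\Gamma_Z$, the variable $h(1)$ is Gaussian with mean $\nu$ and variance $G_U(1,1)-q$. Computing $\mathbf E_Ue^{\pm h(1)}$ in this way gives $\mathbf E_U[e^{-q/2}\cosh\nu]=1$. Hence
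$$\mathbf E_U[\cosh\nu-1]\le C\,\mathbf E_U[e^{-q/2}(\cosh\nu-1)]=C\,\mathbf E_U[1-e^{-q/2}]\le Cr^\beta .$$
Given the measures, $\cosh\nu$ has mean $\prod_{\Gamma_Z}\cosh|\mu|\ge1+\sum_{\Gamma_Z}(\cosh|\mu|-1)$. Since $F$ has degree at least two, $F(\mu)\le C(\cosh|\mu|-1)$, and the lemma follows. □

For a smooth function $\rho\ge0$ with compact support in $U$, and for $b>0$, define the density
$$N=\exp\big(-b\,h(\rho)-\tfrac12b^2G_U(\rho,\rho)\big).\tag{3.3}$$
The next lemma says that this tilt does not favor any positive cluster.

LEMMA 3.3. *For measurable $\Phi\ge0$, we have $\mathbf E_U\big[N\sum_{\sigma(\mu)=1}\Phi(\mu)\big]\le\frac12M_U(\Phi)$.*

PROOF. By (A2)(a) and (A1), the left side equals
$$\tfrac12\int\Phi(\mu)\exp\big(-b\mu(\rho)-\tfrac12b^2(G_U-G_{U\setminus K(\mu)})(\rho,\rho)\big)\,M_U(d\mu).$$
The exponent is nonpositive. □

**4. Two ensembles with the same field.** Let $(\mathbf P_U)$ and $(\mathbf P'_U)$ be cluster ensembles in $D$. Primes refer to the second one.

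LEMMA 4.1. *Let $F$ be a monomial such that $M_V(F)=M'_V(F)$ for all open $V\subset D$. Let $Z\subset U$ be a closed ball of radius $r$, and define $N$ by (3.3) with $\rho$ supported in $Z$. Then*
$$\mathbf E'_U[NY_F]\le\mathbf E_U[NY_F]+Cr^\beta,$$
*where $C$ does not depend on $Z$, $\rho$ or $b$.*

PROOF. Work under $\mathbf P'_U$. Let $V=U\setminus\widehat Z$, and let $h^V$ be the signed sum of $\Gamma\setminus\Gamma_Z$. Given $\Gamma_Z$, it is a GFF in $V$. The distribution $h-h^V$ is supported in $\widehat Z$, so $h$ and $h^V$ agree in $V$. Since $h^V(\rho)=0$, the density $N$ is a function of $\Gamma_Z$.

Split $Y_F$ into the contributions of $\Gamma_Z$ and of the other clusters. Lemmas 3.3 and 3.2 bound the first part, and (A2)(b) computes the second. We get
$$\mathbf E'_U[NY_F]\le Cr^\beta+\mathbf E'_U\big[N\cdot\tfrac12M'_V(F)\big].\tag{4.1}$$

Let $\Psi_F$ be the function in (A3) for the *first* ensemble. For every fixed $V$, the mean of $\Psi_F(V,\cdot)$ at a GFF in $V$ is $\frac12M_V(F)=\frac12M'_V(F)$. Therefore
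$$\mathbf E'_U\big[N\cdot\tfrac12M'_V(F)\big]=\mathbf E'_U[N\Psi_F(V,h^V)]=\mathbf E'_U[N\Psi_F(V,h)]\le\mathbf E'_U[N\Psi_F(U,h)].$$
The last expectation involves only $h$, which has the same law under $\mathbf P_U$ and $\mathbf P'_U$. By (A3) it equals $\mathbf E_U[NY_F]$. Combine this with (4.1). □

Fix a smooth probability density $\rho$ supported in the unit ball, and let $\rho_z=r^{-d}\rho((\cdot-z)/r)$. For $t>0$, let $N_z$ be the density (3.3) for $\rho_z$ and $b=tr^\beta$.

LEMMA 4.2. *Fix $t>0$, a monomial $F$ and $0\le k\in C_c^\infty(U)$. As $r\to0$,*
$$\int k(z)\,\mathbf E_U[N_zY_F]\,dz=\tfrac12M_U(F)\int k(z)\,dz-\tfrac12tr^\beta M_U(F\,\mu(k))+o(r^\beta).$$

PROOF. Put $R_z=N_z-1+b\,h(\rho_z)$. A Gaussian computation gives $\mathbf E_U[R_zR_w]=e^x-1-x$, where
$$0\le x=b^2G_U(\rho_z,\rho_w)\le Ct^2\min\{1,(r/|z-w|)^{d-2}\}.$$
Since $2(d-2)\ge d-1$, we have $\mathbf E_U[R_zR_w]\le C_t(r/|z-w|)^{d-1}$. This kernel is integrable, so $\int k(z)R_z\,dz$ has $L^2$ norm $O(r^{(d-1)/2})=o(r^\beta)$. Moreover $\int k(z)h(\rho_z)\,dz\to h(k)$ in $L^2$. Since $Y_F\in L^2$, the claim follows from (3.2). □

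THEOREM 4.1. *We have $\mathbf P_U=\mathbf P'_U$ for every open $U\subset D$.*

PROOF. We first show, by induction on the degree, that $M_U(F)=M'_U(F)$ for all monomials $F$ and all $U$. Degree two is (3.1). Suppose the equality holds for $F$ in all open subsets of $D$. Apply Lemma 4.1 to $N_z$, integrate against $k(z)\,dz$, and expand both sides by Lemma 4.2. The terms of order one cancel. Divide by $\frac12tr^\beta$ and let $r\to0$. We obtain
$$M_U(F\,\mu(k))\le M'_U(F\,\mu(k))+\frac Ct\int k(z)\,dz .$$
Here $C$ does not depend on $t$. Letting $t\to\infty$ and then exchanging the ensembles, we get $M_U(F\mu(k))=M'_U(F\mu(k))$ for all $0\le k\in C_c^\infty(U)$. Clusters do not charge the complement of $U$, so this extends to all continuous $k\ge0$. The induction is complete.

The finite measures $|\mu|^2M_U(d\mu)$ and $|\mu|^2M'_U(d\mu)$ thus give the same mixed moments to $(\mu(f_1),\dots,\mu(f_m))$, for any continuous $f_j\ge0$. By Lemma 3.1 they have exponential moments. So $M_U=M'_U$ for all $U$.

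By (A2)(a), the $m$th factorial moment measure of the unsigned clusters in $U$ is obtained by integrating the $(m-1)$st one in $U\setminus K(\mu)$ against $M_U(d\mu)$. Hence all factorial moment measures of the two ensembles agree. Let $u\ge0$ be bounded, measurable, and zero on $\{|\mu|<\eta\}$ for some $\eta>0$. Then $\sum_\mu u(\mu)\le CS$ has an exponential moment, so its law is determined by its moments. Thus the unsigned configurations have the same Laplace functional. The signs are independent and uniform in both ensembles, which completes the proof. □

**5. Lattice limits and locality.** From now on $d\in\{3,4,5\}$, and the lattice domains in any one statement lie in a fixed ball. The first claim of Lemma 3.1 holds on the lattice with the same proof. So $S_\varepsilon=S(\Gamma_\varepsilon)$ has moments bounded uniformly in $\varepsilon$, and the laws of $\Gamma_\varepsilon$ are tight.

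For a configuration $\Gamma$, let $T(\Gamma)$ be the sequence of finite measures
$$T_n^\pm=\sum_{\sigma(\mu)=\pm1}\mu^{\otimes n},\qquad n\ge2 .$$
It determines $\Gamma$, since it gives the moments of the two compactly supported measures $\sum_{\sigma(\mu)=\pm1}|\mu|^2\delta_\mu$.

LEMMA 5.1. *Suppose that $\Gamma_\varepsilon\to\Gamma$ in law. Then $\Gamma$ has independent uniform signs, and $(\Gamma_\varepsilon,h_\varepsilon,T(\Gamma_\varepsilon))$ converges in law to $(\Gamma,\sum\sigma(\mu)\mu,T(\Gamma))$.*

PROOF. Invariance under resampling of the signs passes to the limit. In view of the moment bounds, it remains to prove that
$$\lim_{\eta\to0}\limsup_{\varepsilon\to0}\mathbf E\sum_{\mathcal C}|\mu_{\mathcal C}|^21_{\{|\mu_{\mathcal C}|\le\eta\}}=0.\tag{5.1}$$
Write $|\mu_{\mathcal C}|=m'_{\mathcal C}+m''_{\mathcal C}$, where $m'_{\mathcal C}$ comes from the vertices with $|\varphi|>L$. The sum in (5.1) is at most
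$$\sum_{\operatorname{diam}\mathcal C\le s}|\mu_{\mathcal C}|^2+\sum_{\mathcal C}|\mu_{\mathcal C}|\,m'_{\mathcal C}+\eta\sum_{\operatorname{diam}\mathcal C>s}m''_{\mathcal C}.$$
By Proposition 2.1(i), $\mathbf E[|\varphi(x)\varphi(y)|;x\leftrightarrow y]=\mathbf E[\varphi(x)\varphi(y)]$. Summing over $|x-y|\le s$ shows that the first term has mean at most $Cs^2$ for $\varepsilon\le s$. In the same way, with $\xi$ standard normal,
$$\mathbf E\big[|\varphi(x)\varphi(y)|;\,x\leftrightarrow y,\ |\varphi(x)|>L\big]=\mathbf E\big[\varphi(x)\varphi(y);|\varphi(x)|>L\big]\le\mathbf E[\varphi(x)\varphi(y)]\;\mathbf E[\xi^2;|\xi|>cL].$$
So the second term has mean at most $C\,\mathbf E[\xi^2;|\xi|>cL]$. By Proposition 2.2, the third has mean at most $C\eta Ls^{-\beta}$. Let $\eta\to0$, and then $s\to0$ and $L\to\infty$. □

Consider triples $W\Subset O\Subset O'$ in $\mathcal W$. For each triple fix $\chi\in C_c^\infty(O)$ equal to $1$ near $\overline W$. Let $T_\varepsilon^W$ be defined like $T(\Gamma_\varepsilon)$, but with the clusters replaced by the components of the graph of vertices in $W$ and open edges between them. It depends only on the vertex values and edge states in $W$.

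Suppose that $\mathcal U_\varepsilon\to U\Supset O'$. At the vertices we have the Markov decomposition
$$\varphi=\varphi^O+\varepsilon^\beta H_\varepsilon,\tag{5.2}$$
where $\varphi^O$ is the GFF in $O^\varepsilon$, and $H_\varepsilon$ is independent of $\varphi^O$ and discrete harmonic in $O$. The variance of $H_\varepsilon$ is bounded on compact subsets of $O$, uniformly in $\varepsilon$. By the interior estimates for discrete harmonic functions, $H_\varepsilon$ converges in law to $H$, where $h=h^O+H$ is the Markov decomposition of the GFF in $U$. This convergence holds as distributions, jointly with the uniform convergence of discrete derivatives up to order two on compact subsets of $O$.

We also note that $h^O$ is a fixed function of $h|_{O'}$. Indeed, let $\tilde f$ be $f1_O$ minus its balayage on $\partial O$. Then $h^O(f)$ is the $L^2$ limit of the values of $h$ on mollifications of $\tilde f$, at a rate that does not depend on $U$. Taking fast subsequences for countably many $f$ gives one measurable map that serves for all $U\Supset O'$. The same is then true of $h^O+\chi H$.

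THEOREM 5.1. *Every sequence of meshes tending to $0$ has a subsequence with the following property. There is a measurable family $(\mathbf P_U)$, indexed by all bounded open sets, such that the law of $\Gamma_\varepsilon$ converges to $\mathbf P_U$ whenever $\mathcal U_\varepsilon\to U$ along this subsequence or a part of it. The family satisfies* (A1), (A3) *and* (A4).

PROOF. Choose the subsequence so that, for every triple, the pair $(h^O_\varepsilon,T^W_\varepsilon)$ built from the GFF in $O^\varepsilon$ converges in law. Let $\pi(h^O,\cdot)$ be a version of the conditional law of the second component of the limit, given the first.

Now let $\mathcal U_\varepsilon\to U\Supset O'$, and build $T_\varepsilon^W$ from the field in $\mathcal U_\varepsilon$. By Skorokhod's theorem we may assume that $H_\varepsilon\to H$ almost surely, and we condition on these functions. The variable $T_\varepsilon^W$ is unchanged if $H_\varepsilon$ is replaced by $\chi H_\varepsilon$ in (5.2). By the Cameron–Martin formula, the law of $(h^O_\varepsilon+\chi H_\varepsilon,T_\varepsilon^W)$ is the law considered in the first paragraph, weighted by
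$$\exp\big(h^O_\varepsilon(u_\varepsilon)-\tfrac12G^\varepsilon_{O^\varepsilon}(u_\varepsilon,u_\varepsilon)\big),\qquad u_\varepsilon=-\Delta_\varepsilon(\chi H_\varepsilon).$$
Here $\Delta_\varepsilon$ is the rescaled discrete Laplacian. The functions $u_\varepsilon$ converge uniformly to $u=-\Delta(\chi H)$. So the weights are bounded in $L^2$, and converge jointly with the pair to $\exp(h^O(u)-\frac12G_O(u,u))$. The limiting weight is a function of $h^O$, so it does not change the conditional law $\pi$. We conclude that $(h_\varepsilon,T^W_\varepsilon)$ converges to a pair $(h,T^W)$, in which $h$ is a GFF in $U$ and
$$\text{the conditional law of }T^W\text{ given }h\text{ is }\pi(h^O+\chi H,\cdot).\tag{5.3}$$

Next we let $W$ increase to $U$. Each measure in $T_\varepsilon^W$ is at most the corresponding measure in $T(\Gamma_\varepsilon)$. Let $S_\varepsilon^W$ be the sum of the squared masses of the components in $W$. By Proposition 2.1(ii), $\mathbf ES_\varepsilon^W\ge G^\varepsilon_{W^\varepsilon}(1,1)$, and hence
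$$\limsup_{\varepsilon\to0}\mathbf E[S_\varepsilon-S^W_\varepsilon]\le G_U(1,1)-G_W(1,1).$$
If $n$ vertices of a cluster do not lie in one component in $W$, then some two of them do not. Therefore the total mass of the difference of the $n$th measures is at most $n^2S_\varepsilon^{(n-2)/2}(S_\varepsilon-S_\varepsilon^W)$. By the Cauchy–Schwarz inequality and $S_\varepsilon-S^W_\varepsilon\le S_\varepsilon$, its mean is at most
$$C_n\big(G_U(1,1)-G_W(1,1)\big)^{1/2}+o(1).\tag{5.4}$$
The first term tends to $0$ as $W$ increases to $U$. Thus $(h_\varepsilon,T(\Gamma_\varepsilon))$ has a limit in law that depends only on $U$. By tightness and Lemma 5.1, $\Gamma_\varepsilon$ converges to a law $\mathbf P_U$, which satisfies (A1).

Let $W_m$ be the interior of the union of the closed dyadic cubes of side $2^{-m}$ contained in $U$. A diagonal argument shows that $\mathbf P_{W_m}\to\mathbf P_U$, so $U\mapsto\mathbf P_U$ is measurable. Proposition 2.2 gives (A4), since every point of a limiting support is approached by the corresponding lattice clusters.

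Finally, let $F(\mu)=\prod_{j\le n}\mu(f_j)$. For each triple put
$$\psi_{W,O,O'}(h)=\int T_n^+(f_1\otimes\cdots\otimes f_n)\,\pi(h^O+\chi H,dT).$$
This is a fixed function of $h|_{O'}$, which we set equal to $0$ where it is undefined. Define $\Psi_F(U,h)$ as the supremum of $\psi_{W,O,O'}(h)$ over the countably many triples with $O'\Subset U$, with $\sup\varnothing=0$. It is measurable, nondecreasing in $U$, and depends only on $h|_U$. Take a joint subsequential limit of $(h_\varepsilon,T(\Gamma_\varepsilon),T^W_\varepsilon)$. By (5.3), $\psi_{W,O,O'}(h)\le\mathbf E_U[Y_F\mid h]$ almost surely. By (5.4), the mean of the difference can be made arbitrarily small. This proves (A3). □

**6. Hitting estimates.** For the Markov property we must show that the limit of a lattice cluster is the support of its measure, and that a random walk which comes close to the cluster hits it.

By a box of radius $R$ we mean a box of $\varepsilon\mathbb Z^d$ centered at a vertex. Call it *$\eta$-good* if every component of the open edges inside it with diameter at least $R/2$ has lattice capacity at least $\eta(R/\varepsilon)^{d-2}$ and mass at least $\eta R^{d-\beta}$.

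LEMMA 6.1. *On $\mathbb G_\varepsilon$, a box of radius $R$ is $\eta$-good with probability at least $1-p(\eta)$ when $R/\varepsilon$ is large enough in terms of $\eta$. Here $p(\eta)\to0$ as $\eta\to0$.*

PROOF. We may take $\varepsilon=1$. Proposition 2.3 controls the capacity and the number of vertices. Call a vertex $x$ *low* if $|\varphi(x)|\le a$ and $x$ is connected to distance $R/4$. The first condition is decreasing in the loop soup, and the second is increasing. By the FKG inequality and Proposition 2.2, the mean number of low vertices in the box is at most $CaR^{d-\beta}$. So, outside an event of probability $Cs^c+Cas^{-(d-\beta)}$, every component in question has mass at least $\frac a2(sR)^{d-\beta}$. Choose $s$ small, and then $a$ small. □

Such estimates transfer to lattice domains. Suppose that $\mathcal U_\varepsilon\to U\Supset W$, and consider events that depend only on the vertex values and edge states in $W$. Both in $\mathcal U_\varepsilon$ and on $\mathbb G_\varepsilon$, decomposition (5.2) represents the field in $W$ as $\varphi^O$ plus an independent shift $\varepsilon^\beta\chi H_\varepsilon$, whose Dirichlet energy is tight. Adding or removing a shift of energy at most $A$ changes a probability $p$ to at most $e^{A/2}\sqrt p$. Hence, for every $\delta>0$ there is $\delta'>0$ such that, for small $\varepsilon$,
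$$\text{probability}\le\delta'\text{ on }\mathbb G_\varepsilon\quad\Longrightarrow\quad\text{probability}\le\delta\text{ in }\mathcal U_\varepsilon.\tag{6.1}$$

LEMMA 6.2. *Let $\mathcal U_\varepsilon\to U$, let $Q\subset U$ be compact, and let $\delta,s>0$. There is $s'\in(0,s)$ such that, for small $\varepsilon$, the following holds with probability at least $1-\delta$. If $z\in Q$ and a lattice cluster joins $B(z,s')$ to the complement of $B(z,s)$, then simple random walk from any vertex of $B(z,s')$ hits that cluster before leaving $B(z,s)$, with probability at least $1-\delta$.*

PROOF. Let $r_j=16^{-j}$. For a point $y$, choose at most $C$ boxes of radius comparable to $r_j$ inside the shell $\{r_j/2\le|x-y|\le2r_j\}$. Choose them so that the concentric boxes of half the radius cover the vertices within $\varepsilon$ of the sphere $\{|x-y|=r_j\}$. Call $(y,j)$ good if all these boxes are $\eta$-good.

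A cluster that crosses a good shell contains a component of capacity at least $c\eta(r_j/\varepsilon)^{d-2}$ inside the shell. By the last exit decomposition, a walk from $B(y,r_j)$ hits this component before leaving $B(y,4r_j)$ with probability at least $c\eta$.

We show that long runs of bad shells are very unlikely on $\mathbb G_\varepsilon$. Use lattice units for the moment. Let $g$ be the Green function of $\mathbb Z^d$ and $\mathcal E$ the Dirichlet form. Let $\xi$ be a function supported in $B(y,r)$, and let $\xi'$ be a finitely supported function that vanishes in $B(y,R)$, where $R\ge8r$. The function $u=g\xi'$ is harmonic in $B(y,R)$. Seen from a point of $B(y,R/2)$, the harmonic measure on the boundary of $B(y,R)$ has energy at most $CR^{2-d}$. By the Cauchy–Schwarz inequality,
$$|u|\le CR^{-\beta}g(\xi',\xi')^{1/2}\quad\text{in }B(y,R/2).$$
Let $\zeta$ be a $(C/r)$-Lipschitz cutoff, equal to $1$ on $B(y,r)$ and supported in $B(y,2r)$. Harmonicity gives
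$$\mathcal E(\zeta u)=\sum_{\text{edges }xx'}u(x)u(x')(\zeta(x)-\zeta(x'))^2\le C(r/R)^{d-2}g(\xi',\xi').$$
It follows that
$$|g(\xi,\xi')|=|\langle\xi,\zeta u\rangle|\le g(\xi,\xi)^{1/2}\mathcal E(\zeta u)^{1/2}\le C(r/R)^\beta g(\xi,\xi)^{1/2}g(\xi',\xi')^{1/2}.$$

Thus linear forms in the vertex values of shells $i$ and $j$ have correlation at most $C16^{-\beta|i-j|}$. These bounds are summable, so the hypothesis of Proposition 2.4 holds with $\Lambda=\Lambda(d)$. Given the vertex values, the edges in different shells are independent. Apply Proposition 2.4 to the conditional probabilities that the shells are bad. For small $\varepsilon$ we obtain
$$\mathbf P\big[(y,j)\text{ is bad for all }J\le j<2J\big]\le(Cp(\eta))^{J/\Lambda}.$$

Take a set of at most $C16^{2Jd}$ points $y$ such that every $z\in Q$ is within $r_{2J}$ of one of them. Fix $\eta$ so that $16^{2d}(Cp(\eta))^{1/\Lambda}\le1/2$. With probability at least $1-C2^{-J}$, each of these points has a good shell with $J\le j<2J$.

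Choose $L$ with $(1-c\eta)^L\le\delta$, and use this for $J=J_0,2J_0,\dots,2^{L-1}J_0$. If $J_0$ is large, then by (6.1) all $L$ events hold in $\mathcal U_\varepsilon$ with probability at least $1-\delta$, and also $5r_{J_0}<s$. Put $s'=r_{2^LJ_0}$. On these events, for every $z\in Q$, there are $L$ good shells at distinct scales that separate $B(z,s')$ from the complement of $B(z,s)$. The walk has $L$ successive chances to hit the cluster, each of conditional probability at least $c\eta$. □

**7. Markov property.** We work along the subsequence of Theorem 5.1. Let $\mathcal U_\varepsilon\to U$. By Skorokhod's theorem, we realize the lattice fields and a configuration $\Gamma$ of law $\mathbf P_U$ on one probability space, so that $\Gamma_\varepsilon\to\Gamma$ almost surely. Enumerate $\Gamma$ measurably. For each $\mu\in\Gamma$, let $\mathcal C_\varepsilon(\mu)$ be the matching lattice cluster, whose measure and sign converge to those of $\mu$.

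Every point of $K(\mu)$ is approached by $\mathcal C_\varepsilon(\mu)$. Since $\mu$ has no atoms, the diameter of $\mathcal C_\varepsilon(\mu)$ stays bounded below. Conversely, by Lemma 6.1 and (6.1), we have the following for every compact $Q\subset U$ and $s>0$:

$(*)$ *With probability tending to $1$ as $\varepsilon\to0$ and then $\eta\to0$, every lattice cluster of diameter at least $s$ that meets $Q$ has mass at least $\eta$ in the $s$-neighborhood of $Q$.*

To see this, cover $Q$ by finitely many half boxes whose full boxes are small. A cluster as in $(*)$ has a component of large diameter in one of these boxes.

It follows from $(*)$ that, with probability tending to $1$, the cluster $\mathcal C_\varepsilon(\mu)$ avoids any given compact subset of $U\setminus K(\mu)$.

Now let $Z=\overline{B(z_0,r)}\subset U$. Let $Z_\varepsilon$ be the union of the closures of the lattice clusters that contain a vertex of $B(z_0,r_\varepsilon)$. We choose a deterministic sequence $r_\varepsilon\downarrow r$ so slowly that, for each cluster $\mu$ of the enumeration, the probability that $\mu\in\Gamma_Z$ and $\mathcal C_\varepsilon(\mu)\not\subset Z_\varepsilon$ tends to $0$. If $\mu\notin\Gamma_Z$, then $\mathcal C_\varepsilon(\mu)$ avoids a neighborhood of $Z$ with probability tending to $1$, by the preceding paragraph. So the part of $\Gamma_\varepsilon$ in $Z_\varepsilon$ converges in probability to $\Gamma_Z$, and the remaining part converges to $\Gamma\setminus\Gamma_Z$.

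LEMMA 7.1. *Let $(A_\varepsilon,A)$ be either $(\overline{\mathcal C_\varepsilon(\mu)},K(\mu))$ for a cluster of the enumeration, or $(Z_\varepsilon,\widehat Z)$. Every subsequence has a further subsequence along which $\mathcal U_\varepsilon\setminus A_\varepsilon\to U\setminus A$ almost surely.*

PROOF. First, $A_\varepsilon$ avoids each compact subset $Q$ of $U\setminus A$ with probability tending to $1$. We have seen this in the first case. In the second case, a cluster of $Z_\varepsilon$ that meets $Q$ has diameter bounded below. By $(*)$ it has mass bounded below in a neighborhood of $Q$ at positive distance from $\widehat Z$. This contradicts the convergence to $\Gamma_Z$.

It therefore suffices to show that, in probability,
$$\big(G^\varepsilon_{\mathcal U_\varepsilon\setminus A_\varepsilon}(1,1)-G_{U\setminus A}(1,1)\big)_+\to0.\tag{7.1}$$
Indeed, along a subsequence both properties then hold almost surely, the first one for countably many $Q$. The lower bound on the Green function follows from the first property by monotonicity.

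Let $X$ be Brownian motion started from a uniform point of a large ball. Let $X^\varepsilon$ be the rescaled random walk, coupled so that $X^\varepsilon\to X$ locally uniformly, and take both independent of the fields and of $\Gamma$. Write $\tau(V)$ for the exit time of $X$ from $V$. Write $\tau_\varepsilon(\mathcal V)$ for the lifetime of $X^\varepsilon$ when the underlying metric graph diffusion is killed on leaving $\mathcal V$. Up to normalizations that converge to the same constant, the two terms in (7.1) are the conditional means of $\tau_\varepsilon(\mathcal U_\varepsilon\setminus A_\varepsilon)$ and $\tau(U\setminus A)$. These times are uniformly integrable. So it is enough to prove
$$\big(\tau_\varepsilon(\mathcal U_\varepsilon\setminus A_\varepsilon)-\tau(U\setminus A)\big)_+\to0\quad\text{in probability}.\tag{7.2}$$

Since $\mathcal U_\varepsilon\to U$, we have $\liminf\tau_\varepsilon(\mathcal U_\varepsilon)\ge\tau(U)$, and the means converge. Hence $\tau_\varepsilon(\mathcal U_\varepsilon)\to\tau(U)$ in $L^1$. This proves (7.2) on the event $\{\tau(U\setminus A)=\tau(U)\}$.

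On the complementary event, $X$ leaves $U\setminus A$ at a point of $A\cap U$. By exhaustion we may assume that this point lies in a fixed compact set $Q\subset U$. Given $\delta$ and a small $s$, take $s'$ from Lemma 6.2. Let $\theta$ be the first time at which $X^\varepsilon$ is within $s'/2$ of $A\cap Q$, and let $z\in A\cap Q$ be a nearest point at that time. Given the fields and $\Gamma$, the time $\theta$ is a stopping time of the walk. For small $\varepsilon$ we have $\theta\le\tau(U\setminus A)$. By compactness, with probability tending to $1$, the set $A_\varepsilon$ meets $B(z',s')$ for all $z'\in A\cap Q$.

In the first case, $\mathcal C_\varepsilon(\mu)$ leaves $B(z,s)$ as soon as $3s<\operatorname{diam}K(\mu)$ and $\varepsilon$ is small. In the second case, if $\operatorname{dist}(z,Z)>2s$, then any cluster of $Z_\varepsilon$ that meets $B(z,s')$ leaves $B(z,s)$. In both situations Lemma 6.2 applies. Except with probability $2\delta+o(1)$, the walk hits $A_\varepsilon$ after time $\theta$ and before it leaves $B(z,s)$. In the remaining situation the walk is within $3s$ of the ball $Z$. It then enters $Z$ after a delay that tends to $0$ in probability as $\varepsilon\to0$ and then $s\to0$.

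The time needed to leave $B(z,s)$ also tends to $0$ with $s$. Letting $s\to0$ and $\delta\to0$ proves (7.2). □

PROOF OF THEOREM 2.1. Uniqueness is Theorem 4.1. Let $d\in\{3,4,5\}$, and let $(\mathbf P_U)$ be given by Theorem 5.1. We verify (A2). Write $\mathbf P^\varepsilon_{\mathcal V}$ for the law of the lattice configuration in $\mathcal V$.

Let $a$ and $g$ be bounded continuous functions of a configuration. Let $\Gamma_\varepsilon^1$ be the part of $\Gamma_\varepsilon$ in $Z_\varepsilon$, and $\Gamma_\varepsilon^2$ the rest. By Proposition 2.1(iii),
$$\mathbf E[a(\Gamma^1_\varepsilon)g(\Gamma^2_\varepsilon)]=\mathbf E\big[a(\Gamma^1_\varepsilon)\,\mathbf P^\varepsilon_{\mathcal U_\varepsilon\setminus Z_\varepsilon}(g)\big].$$
The left side tends to $\mathbf E_U[a(\Gamma_Z)g(\Gamma\setminus\Gamma_Z)]$. By Lemma 7.1 and Theorem 5.1, $\mathbf P^\varepsilon_{\mathcal U_\varepsilon\setminus Z_\varepsilon}(g)\to\mathbf P_{U\setminus\widehat Z}(g)$ in probability. This proves (A2)(b).

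For (A2)(a), order the vertices and apply Proposition 2.1(iii) to the cluster of each vertex $x$, on the event that $x$ is the first vertex of this cluster. Summing over $x$ gives
$$\mathbf E\sum_{\mathcal C}a(\mu_{\mathcal C},\sigma(\mu_{\mathcal C}))\,g(\Gamma_\varepsilon\setminus\{\mu_{\mathcal C}\})=\mathbf E\sum_{\mathcal C}a(\mu_{\mathcal C},\sigma(\mu_{\mathcal C}))\,\mathbf P^\varepsilon_{\mathcal U_\varepsilon\setminus\overline{\mathcal C}}(g).$$
Here we take $a$ continuous and supported in $\{\eta\le|\mu|\le1/\eta\}$. Each sum has at most $S_\varepsilon/\eta^2$ nonzero terms, so the sums are uniformly integrable. Lemma 7.1 and Theorem 5.1 let us pass to the limit term by term, which proves (A2)(a).

Thus the restriction of $(\mathbf P_U)$ to the open subsets of $D$ is a cluster ensemble. By Theorem 4.1 it does not depend on the subsequence chosen in Theorem 5.1. So the law of $\Gamma_\varepsilon$ converges to $\mathbf P_U$ whenever $\mathcal U_\varepsilon\to U$. □

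REMARK. Section 7 also shows that, inside $U$, the supports $K(\mu)$ are the Hausdorff limits of the macroscopic lattice clusters. In the loop soup coupling, the clusters of $\mathbb G_\varepsilon$ contained in a fixed ball agree with those of a much larger ball $U$, except on a crossing event. By Proposition 2.2, its probability tends to $0$ as $U$ increases to $\mathbb R^d$. So the supports under $\mathbf P_U$ converge to the whole-space ensemble of [3].

REMARK. Let $f$ be a Möbius map that is finite on $\overline D$, and transform each cluster by $\mu\mapsto f_*(|f'|^{(d+2)/2}\mu)$. This takes a GFF in $U$ to a GFF in $f(U)$, and monomials to monomials. The map $f$ takes closed balls in $D$ to closed balls, and is bi-Lipschitz on $\overline D$. Hence it takes a cluster ensemble in $D$ to a cluster ensemble in $f(D)$. By Theorem 2.1 it takes $\mathbf P_U$ to $\mathbf P_{f(U)}$. The conformal invariance found in [3] is thus a consequence of the axioms.
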